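\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\uw}{\underline w}
\newcommand{\uu}{\underline u}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\begin{document}

\title[Quantum Kac--Moody algebras in characteristic $p$]{The Kazhdan--Lusztig problem for quantum Kac--Moody algebras in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the quantum group of a symmetrizable Kac--Moody algebra over a field of characteristic $p>0$, at a parameter that is not a root of unity. We determine the composition factors of the Verma modules in the dot orbit of any dominant integral weight. Their multiplicities are the ranks of the stalks of Soergel bimodules built from a formal torus. In finite and affine type, for $p$ good, these are the values at $1$ of the $p$-Kazhdan--Lusztig polynomials. For every $p$ we give a Cartan matrix for which they are not.
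\end{abstract}

\maketitle

\section*{Introduction}

In 1979 Kazhdan and Lusztig conjectured that the multiplicity of $L(x\cdot\lambda)$ in the Verma module $M(y\cdot\lambda)$, for $\lambda$ dominant integral, is $P_{y,x}(1)$. This is now a theorem for all complex symmetrizable Kac--Moody algebras \cite{KT}. It also holds for their quantum groups at a generic parameter in characteristic zero \cite{EK,AM}.

The same problem makes sense over a field $k$ of characteristic $p>0$, for $q\in k^\times$ not a root of unity. No nonzero quantum integer vanishes there, and the integrable simple modules keep their classical characters (compare \cite{T}). The other simple modules need not. To our knowledge, their characters had not been determined for general Cartan matrices, even of finite type. We determine them in the orbit of every dominant integral weight, for all symmetrizable Cartan matrices and all $p$.

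Section 1 contains the definitions, and Section 2 states three theorems. The first (\ref{A}) expresses the multiplicities through Soergel bimodules over a completed group algebra. Such multiplicative bimodules occur in \cite{BR,E}. The second (\ref{B}) identifies the answer with the $p$-Kazhdan--Lusztig polynomials of \cite{JW}, in finite and affine type and in good characteristic. The third (\ref{C}) shows that this identification fails in general, already in type $C_3$ for $p=2$.

Section 3 develops the tools. We follow the deformation method of Soergel \cite{S} and Fiebig \cite{F1,F2}, working over a fraction field and at primes of height one. In characteristic $p$ distinct roots can become proportional, which obstructs this method for the linear representation of the Weyl group. On the torus they still define distinct divisors. To compare the two settings we specialize the base ring and count ranks over the new fraction field, a technique used by Libedinsky \cite{Li} to compare two linear representations. Section 4 proves the theorems.

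\section{Definitions}

\subsection{}
Let $C=(c_{ij})_{i,j\in I}$ be a generalized Cartan matrix, with $I$ finite and $d_ic_{ij}=d_jc_{ji}$ for some positive integers $d_i$. Let $X$ be the free abelian group on symbols $\alpha_i,\varpi_i$, with $\langle\alpha_j,\alpha_i^\vee\rangle=c_{ij}$ and $\langle\varpi_j,\alpha_i^\vee\rangle=\delta_{ij}$. Put
\[Q=\bigoplus_i\Z\alpha_i,\qquad \rho=\sum_i\varpi_i,\qquad(\alpha_i,\mu)=d_i\langle\mu,\alpha_i^\vee\rangle.\]
The Weyl group $W$ has simple reflections $s_i$, Bruhat order $\le$, and dot action $y\cdot\mu=y(\mu+\rho)-\rho$. We also write $\alpha_s=\alpha_i$ when $s=s_i$.

Fix a field $k$ of characteristic $p>0$, an element $q\in k^\times$ that is not a root of unity, and a dominant weight $\lambda\in X$. Put $q_i=q^{d_i}$.

\begin{defn}
Let $U$ be the specialization at $q$ of Lusztig's integral form of the quantum group \cite{Lu}. Its subalgebras $U^+$ and $U^-$ are generated by the $E_i$ and the $F_i$, and have the classical characters. We write $M(\mu)=U^-v_\mu$ for the Verma module of highest weight $\mu$, and $L(\mu)$ for its simple quotient.
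\end{defn}

\begin{defn}\label{good}
Suppose that $C$ is indecomposable of finite or affine type. Let $\bar Q$ be the quotient of $Q$ by the radical of its form. The images of the real roots form a finite irreducible root system $\bar\Phi$, possibly nonreduced. Every prime is \emph{good} if $\bar\Phi$ has type $A$. Otherwise $p$ is good if $p>2$ in types $B,C,D,BC$, if $p>3$ in types $G_2,F_4,E_6,E_7$, and if $p>5$ in type $E_8$.
\end{defn}

\subsection{}
We now introduce the bimodules.

\begin{defn}
A \emph{$W$-ring} is a noetherian local domain $(A,\m)$ with an action of $W$ and nonzero elements $a_s\in\m$, one for each simple reflection, such that $f-s(f)\in a_sA$ for all $f\in A$. It is \emph{admissible} if moreover:
\begin{itemize}
\item $A$ is complete and regular, and $s(a_s)\equiv-a_s\pmod{a_s^2}$;
\item for each real root $\beta=w(\alpha_s)$, the ideal $\p_\beta=(w(a_s))$ is prime, depends only on $\pm\beta$, and determines $\pm\beta$.
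\end{itemize}
\end{defn}

For $\Gamma=Q$ or $X$ there are two admissible examples. The first is the completion $k[[\Gamma]]$ of the group algebra $\bigoplus_{\gamma\in\Gamma} kt^\gamma$ at its augmentation ideal, with $a_s=t^{\alpha_s}-1$. The second is the completion $S(\Gamma)$ of $\operatorname{Sym}_{\Z_p}(\Z_p\otimes\Gamma)$ at $(p,\Gamma)$, with $a_s=\alpha_s$. They are admissible because real roots are primitive in $\Gamma$, and two of them are proportional only if they are equal or opposite.

\begin{defn}
Let $A$ be a $W$-ring with fraction field $K$. A \emph{lattice} is a finitely generated torsion-free $A$-module $N$ with a decomposition $N_K=K\otimes N=\bigoplus_{y\in W}N_K^y$. Morphisms are the $A$-linear maps respecting the decompositions. The \emph{stalk} $N^y$ is the projection of $N$ to $N^y_K$. We put $\ch N=\sum_y\rk(N^y)\,y\in\Z W$.
\end{defn}

The ring $A$ acts on the right of $N_K$ by $(n\cdot f)^y=y(f)n^y$. We call $N$ \emph{stable} if this action preserves it. For $N$ stable, put
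\[\theta_sN=\{(n,\;n+n'\cdot a_s):n,n'\in N\}\subset N_K\oplus N_K,\]
with $y$-component $N^y_K\oplus N_K^{ys}$. The right action on it is $(n_1,n_2)\cdot f=(n_1\cdot f,n_2\cdot s(f))$, so $\theta_sN$ is again stable. Multiplying $a_s$ by a unit does not change $\theta_sN$.

\begin{defn}
For a word $\uw=(r_1,\dots,r_n)$ in the simple reflections, the \emph{Bott--Samelson lattice} is $N(\uw)=\theta_{r_n}\cdots\theta_{r_1}A$, where $A$ is placed at the identity of $W$.
\end{defn}

For $e\in\{0,1\}^n$, put $\pi_j(e)=r_1^{e_1}\cdots r_j^{e_j}$ and $\pi=\pi_n$. By induction, $N(\uw)$ is the module of $A$-valued functions on $\{0,1\}^n$ with basis
\begin{equation}\label{basis}
\xi_J(e)=\prod_{j\in J}e_j\,\pi_{j-1}(e)(a_{r_j}),\qquad J\subset\{1,\dots,n\}.
\end{equation}
Its $y$-component consists of the functions supported on $\pi^{-1}(y)$.

\begin{defn}
Let $A$ be admissible and let $\uw$ be a reduced word for $x$. We write $B(x)$ for the indecomposable summand of $N(\uw)$ with nonzero stalk at $x$. Proposition \ref{class} shows that it depends only on $x$. Taking $A=\mathbb F_p[[Q]]$, we define
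\[\kappa^p_{y,x}=\rk B(x)^y.\]
\end{defn}

\begin{rem}\label{abe}
Let ${}^pP_{y,x}$ be the $p$-Kazhdan--Lusztig polynomials \cite{JW} for the realization $s_i(\alpha_j)=\alpha_j-c_{ij}\alpha_i$. Abe \cite{A1,A2} proves that the summands of sums of graded Bott--Samelson lattices over $\operatorname{Sym}_{\Z_p}(\Z_p\otimes X)$ form the Hecke category over $\Z_p$. Its indecomposable object indexed by $x$ has rank ${}^pP_{y,x}(1)$ at $y$.

This object stays indecomposable after completion. Indeed, its endomorphism ring modulo $(p,X)$ is a finite-dimensional graded algebra with local part of degree zero, and is therefore local. Thus $\rk B(x)^y={}^pP_{y,x}(1)$ for $A=S(X)$.
\end{rem}

\section{Main theorems}

\begin{thm}\label{A}
For every symmetrizable $C$, every prime $p$, and all $x,y\in W$,
\[[M(y\cdot\lambda):L(x\cdot\lambda)]=\kappa^p_{y,x}.\]
In particular these multiplicities are independent of $q$ and $\lambda$, and depend on $k$ only through $p$.
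\end{thm}

\begin{thm}\label{B}
If $C$ is indecomposable of finite or affine type and $p$ is good, then for all $x,y\in W$,
\[[M(y\cdot\lambda):L(x\cdot\lambda)]={}^pP_{y,x}(1).\]
\end{thm}

\begin{thm}\label{C}
Let $I=\{0,1,\dots,p\}$. Suppose that the nodes $1,\dots,p$ form a diagram of type $A_p$, and that $0$ is joined only to $1$, with $c_{10}=-p$ and $c_{01}=-1$. Then there are $x,y\in W$ such that
\[[M(y\cdot\lambda):L(x\cdot\lambda)]\ne{}^pP_{y,x}(1).\]
For $p=2$ this matrix has type $C_3$.
\end{thm}

\begin{rem}
The matrix $(\kappa^p_{y,x})$ is unitriangular, so Theorem \ref{A} determines every $\ch L(x\cdot\lambda)$. Formula \eqref{rec} computes its entries from ranks of finite matrices. We do not treat singular or nonintegral highest weights.
\end{rem}

\begin{rem}
Theorem \ref{B} covers all primes for $\mathfrak{sl}_n$ and $\widehat{\mathfrak{sl}}_n$. By \cite{W}, the classical formula therefore fails for $U_q(\mathfrak{sl}_n)$ at some primes exponentially large in $n$.

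The role of $p$ can be seen by hand in type $B_2$. Let $\alpha_1$ be short, and let $\mu$ have coordinates $(-1,0)$. In $M(\mu)/U^-F_2v_\mu$ the vector
\[w=F_2F_1^2v_\mu-(q^2+q^{-2})F_1F_2F_1v_\mu\]
satisfies $E_2w=0$ and $E_1w=-2F_2F_1v_\mu$. It is singular exactly when $p=2$, whatever $q$ is.
\end{rem}

\begin{rem}
For linear realizations, the canonical basis depends only on the residue field and the Cartan matrix \cite{H}. Theorems \ref{A} and \ref{C} show that this does not extend to the action on a formal torus.
\end{rem}

\section{Localization of lattices and of Verma modules}

\subsection{}
Choose a total order $\preceq$ on $W$ refining the Bruhat order. For a lattice $N$ and a subset $\Omega\subset W$, put $N_\Omega=N\cap\bigoplus_{z\in\Omega}N_K^z$, and
\[N_{[y]}=N_{\preceq y}/N_{\prec y}\subset N^y,\qquad N^{\succeq y}=N/N_{\prec y},\qquad N^{\succ y}=N/N_{\preceq y}.\]
Let $m_y(N)$ be the dimension of the image of $N_{[y]}$ in $N^y/\m N^y$.

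In this subsection $A$ is admissible, and $\p$ denotes a prime of height one. We use repeatedly that a free $A$-module is the intersection of its localizations at these primes. Write $A_\p(y)$ for $A_\p$ placed at $y$. If $\p=\p_\beta$, put
\[D(y)=\{(f,g)\in A_\p(y)\oplus A_\p(s_\beta y):f\equiv g\bmod\p\}.\]

The next definition is a lattice version of the sheaves of Braden and MacPherson \cite{BM}. The arguments of this subsection adapt \cite{F1,F2}.

\begin{defn}
A lattice $N$ is \emph{perfect} if:
\begin{itemize}
\item[(a)] every $N_{[y]}$ is free;
\item[(b)] every $N^y$ is free;
\item[(c)] for $\p=\p_\beta$, the localization $N_\p$ is isomorphic to a direct sum of pieces $A_\p(y)$ and $D(y)$ with $y<s_\beta y$; for every other $\p$, it is a direct sum of pieces $A_\p(y)$.
\end{itemize}
\end{defn}

A perfect lattice is free by (a), and then stable by (c). Its direct summands are perfect, since the pieces in (c) have local endomorphism rings.

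Given (c), condition (a) does not depend on $\preceq$. To see this, take two consecutive elements that are incomparable in the Bruhat order. They do not differ by a reflection. The corresponding two-step subquotient of $N$ is free and splits at every $\p$, so it splits. On the finite support of $N$, any two orders are related by such exchanges.

\begin{lem}\label{extend}
If $N$ and $N'$ are perfect, every morphism $N^{\succeq x}\to N'^{\succeq x}$ lifts to a morphism $N\to N'$.
\end{lem}

\begin{proof}
It suffices to lift a morphism $f:N^{\succ y}\to N'^{\succ y}$ by one step. The lattice $N^{\succeq y}$ is the fibre product of $N^{\succ y}$ and $N^y$ over $N^y/N_{[y]}$. The kernel of $N^{\succ y}\to N^y/N_{[y]}$ is
\[H=N^{\succeq y}\cap\bigoplus_{z\succ y}N_K^z.\]
As $N^{\succeq y}$ is free, $H=\bigcap_\p H_\p$.

Suppose that $\p=\p_\beta$ and $z=s_\beta y>y$. By (c), the $z$-component splits off from $N_\p^{\succ y}$, and $H_\p$ is obtained by multiplying that component by $\p$. For all other $\p$ we have $H_\p=N_\p^{\succ y}$. The same description holds for $N'$, so $f(H)\subset H'$.

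Thus $f$ induces a map $N^y/N_{[y]}\to N'^y/N'_{[y]}$. By (b) it lifts to a map $N^y\to N'^y$. Together with $f$, this gives a morphism of the fibre products.
\end{proof}

\begin{lem}\label{theta}
If $N$ is perfect, so is $\theta_sN$.
\end{lem}

\begin{proof}
We begin with (c), one piece of $N_\p$ at a time. If $y(a_s)\notin\p$, then $a_s$ acts invertibly on the right of the piece containing $y$. Applying $\theta_s$ gives that piece and its right translate by $s$. If $\p=\p_\beta$, then $y(\alpha_s)\ne\pm\beta$, so $y<s_\beta y$ implies $ys<s_\beta ys$.

Otherwise $s_\beta y=ys>y$. Put $b=y(a_s)$, so that $ys(a_s)=-ub$ with $u\equiv1\pmod b$. Clearly $\theta_sA_\p(y)=D(y)$. Take $n=(n_1,n_2)$ and $n'=(n_1',n_2')$ in $D(y)$. The two components of $(n,n+n'\cdot a_s)$ can be written as
\[(n_1,\;n_2-ubn'_2)\quad\text{and}\quad(n_1+bn_1',\;n_2).\]
These run over all pairs of elements of $D(y)$ that are congruent modulo $bD(y)$. Hence $\theta_sD(y)\simeq D(y)^{\oplus2}$.

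For (a) and (b), fix $y<ys$ and put $b=y(a_s)$.

To prove (a), order the cosets $\{y,ys\}$ by the length of $y$, and put $ys$ immediately after $y$. This refines the Bruhat order. We have $(\theta_sN)_\Omega=\theta_s(N_\Omega)$ whenever $\Omega s=\Omega$. So the subquotient of $\theta_sN$ at $\{y,ys\}$ is $\theta_sL$, where $L$ is the subquotient of $N$ there. Since $L$ is free, (c) gives $bL^y\oplus bL^{ys}\subset L$. It follows from the definition of $\theta_s$ that $(\theta_sL)_{\{y\}}\simeq L\cdot a_s$ and $(\theta_sL)^{ys}\simeq L$. Both are free.

Finally, the stalks of $\theta_sN$ at $y$ and $ys$ are both isomorphic to
\[L'=\operatorname{im}(N\to N^y\oplus N^{ys})+b(N^y\oplus N^{ys}).\]
The kernel of the surjection $L'\to N^y$ contains $bN^{ys}$. By (c) it lies in $N^{ys}\cap bN^{ys}_{(b)}$, which equals $bN^{ys}$ because $N^{ys}$ is free and $b$ is prime. So $L'$ is free.
\end{proof}

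\begin{prop}\label{class}
The $B(x)$ are well defined, and they are all the indecomposable perfect lattices. The multiplicity of $B(y)$ in a perfect lattice $N$ is $m_y(N)$.
\end{prop}

\begin{proof}
Since $A$ is complete, indecomposable lattices have local endomorphism rings. For a reduced word $\uw$ of $x$, the lattice $N(\uw)$ is perfect by Lemma \ref{theta}. It is supported on $\{y\le x\}$ and has rank one at $x$. Choose $B(x)$ using this word. An endomorphism of $B(x)$ that is the identity at $x$ is invertible.

Let $N$ be perfect with $m_y(N)>0$. There are $n\in N_{[y]}$ and a linear form on $N^y$ taking the value $1$ on $n$. They define morphisms
\[B(y)^{\succeq y}\longrightarrow N^{\succeq y}\longrightarrow B(y)^{\succeq y}\]
whose composite is the identity. By Lemma \ref{extend}, $B(y)$ is a summand of $N$.

This applies to the last element $y$ of the support of $N$, which proves the first assertion. It also shows that $m_y(B(x))=0$ for $y\ne x$. Since $m_x(B(x))=1$, the second assertion follows.
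\end{proof}

Write $m_y^A(\uw)=m_y(N(\uw))$. For $A$ admissible we obtain
\begin{equation}\label{rec}
(1+r_1)\cdots(1+r_n)=\sum_ym^A_y(\uw)\ch B(y).
\end{equation}
By unitriangularity, the numbers $m_y^A(\uw)$ and the ranks of the $B(x)^y$ determine each other.

\subsection{}
The numbers $m_y^A(\uw)$ make sense for any $W$-ring, even if $W$ does not act faithfully. The following is an analogue of the comparison in \cite{Li}.

\begin{prop}\label{change}
Let $\varphi:A\to A'$ be an equivariant local homomorphism of $W$-rings, with $A$ admissible. Suppose that each $\varphi(a_s)$ is a unit times $a_s'$. Then $m_y^A(\uw)=m_y^{A'}(\uw)$ for all $y$ and $\uw$.
\end{prop}

\begin{proof}
We may assume that $\varphi(a_s)=a'_s$. Let $N$ and $N'$ be the two Bott--Samelson lattices. The basis \eqref{basis} shows that $A'\otimes_AN=N'$.

By (a), $N_{\preceq y}$ is a direct summand of the module $N$. So $A'\otimes N_{\preceq y}$ is a direct summand of $N'$ contained in $N'_{\preceq y}$. Both have rank $\#\{e:\pi(e)\preceq y\}$ over the fraction field of $A'$, so they are equal. Hence $A'\otimes N_{[y]}=N'_{[y]}$.

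The map $A'\otimes N^y\to N'^y$ is surjective. Its source is free by (b), and its target has the same rank, so it is bijective. The inclusion $N'_{[y]}\subset N'^y$ is thus the base change of $N_{[y]}\subset N^y$. Since $\varphi$ is local, the two inclusions have the same rank over the residue fields.
\end{proof}

In particular $\mathbb F_p[[Q]]$, $k[[Q]]$ and $k[[X]]$ all give the numbers $\kappa^p_{y,x}$. Likewise $S(Q)$ and $S(X)$ both give ${}^pP_{y,x}(1)$.

\subsection{}\label{def}
Now let $A=k[[Q]]$, with fraction field $K$. For a noetherian commutative $A$-algebra $R$, let $\mathcal O_R$ be the category of graded modules $M=\bigoplus_{\mu\le\lambda}M_\mu$ with the following structure. Each $M_\mu$ is a finitely generated $R$-module. The algebras $U^\pm$ act $R$-linearly and compatibly with the grading. On $M_\mu$ we have
\[E_iF_j-F_jE_i=\delta_{ij}\,\frac{t^{\alpha_i}q^{(\alpha_i,\mu)}-q^{-(\alpha_i,\mu)}}{q_i-q_i^{-1}}.\]
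After adjoining square roots of the $t^{\alpha_i}$ and rescaling the $E_i$, these are the usual deformed weight modules. So we have a triangular decomposition, and Verma modules $M_R(\mu)\simeq R\otimes U^-$ with contravariant forms. For $R=A/\m=k$ we recover $M(\mu)$.

\begin{lem}\label{det}
Up to a factor in $k^\times$, the determinant of the contravariant form on $M_A(\mu)_{\mu-\eta}$ is
\[\prod_{\beta>0}\ \prod_{n\ge1}\bigl(t^\beta q^{2(\beta,\mu+\rho)-n(\beta,\beta)}-1\bigr)^{\operatorname{mult}(\beta)\,\mathsf P(\eta-n\beta)}.\]
Here $\beta$ runs over all positive roots, and $\mathsf P$ is Kostant's partition function.
\end{lem}

\begin{proof}
Over $\mathbb Q(v)$, with an indeterminate $v$ in place of $q$, this formula holds up to a nonzero scalar. This is the quantum Shapovalov determinant \cite[\S4.1]{J}. Take a basis of the integral form. Both sides are polynomials in the $t^{\alpha_i}$, and we set these variables equal to zero. We find that the scalar is the determinant of Lusztig's form on $U^-_{-\eta}$, up to a sign and powers of $v$ and of the $1-v^{2d_i}$. So it suffices to show that Lusztig's form is nondegenerate over $k$.

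We use Kac's proof of the denominator formula \cite[\S10.4]{K}; compare \cite{T}. Let $\bar U^\pm$ be the quotients of $U^\pm$ by the radicals. They form a quantum double with a Casimir operator, constructed as in \cite[\S6.1]{Lu}. Expand the character of the trivial module in Verma characters of this double. Since $q$ has infinite order, we get
\[e^\rho/\ch\bar U^-=\sum_{\nu\le0,\ (\nu,\nu+2\rho)=0}c_\nu e^{\nu+\rho},\qquad c_0=1.\]
By the Serre relations, $\bar U^-/\bar U^-F_i$ is integrable for the $i$-th quantum $\mathfrak{sl}_2$. Thus $(1-e^{-\alpha_i})\ch\bar U^-$ is $s_i$-invariant, and the displayed series is anti-invariant under $W$.

Each orbit in its support therefore contains a dominant element $\nu+\rho$. The conditions $\nu\le0$ and $(\nu,\nu+2\rho)=0$ then force $\nu=0$. So the series is the Weyl denominator, and $\bar U^-=U^-$.
\end{proof}

From now on we abbreviate $M_R(y\cdot\lambda)$ to $M_R(y)$, with generator $v_y$.

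\begin{lem}\label{verma}\leavevmode
\begin{enumerate}
\item The $M_K(\mu)$ are simple, and there are no nonsplit extensions between them.
\item Every composition factor of $M_k(y)$ is some $L(z\cdot\lambda)$ with $z\ge y$.
\item Let $R=A_\p$, with $\p$ of height one. Then $\Ext^1(M_R(z),M_R(y))$ is $R/\p R$ if $\p=\p_\beta$ and $z=s_\beta y>y$. Otherwise it is zero.
\end{enumerate}
\end{lem}

\begin{proof}
The determinants are nonzero in $K$, so the $M_K(\mu)$ are simple and self-dual. An extension of $M_K(\mu)$ by $M_K(\nu)$ splits unless $\mu<\nu$. By duality it splits in that case too. This proves (1).

Take $\mu=y\cdot\lambda$ in Lemma \ref{det}. A factor is a unit of $A$ unless its exponent of $q$ is zero. For $\beta$ imaginary, $y^{-1}\beta$ is positive, so $(\beta,y(\lambda+\rho))>0\ge(\beta,\beta)$ and the factor is a unit. For $\beta$ real, the exponent vanishes exactly when $s_\beta y>y$ and $y\cdot\lambda-n\beta=s_\beta y\cdot\lambda$.

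Let $R$ be an $A$-algebra that is a discrete valuation ring in which no $t^\beta-1$ is zero, and let $F$ be its residue field. The Jantzen filtration $(M^i)$ of $M_F(y)$ then satisfies
\begin{equation}\label{sum}
\sum_{i>0}\ch M^i=\sum_{\beta>0\text{ real},\ s_\beta y>y}\operatorname{val}(t^\beta-1)\,\ch M_F(s_\beta y),
\end{equation}
and $M^1$ is the radical. Taking $R=k[[u]]$ and $t^{\alpha_i}\mapsto1+u$ gives (2) by induction on the depth of the composition factor.

Now take $R=A_\p$. By \eqref{sum}, $M_F(y)$ is simple unless $\p=\p_\beta$ and $s_\beta y>y$. In that case $M_F(s_\beta y)$ is simple, $M^1\simeq M_F(s_\beta y)$, and $M^2=0$.

Verma modules have no self-extensions, so let $z\ne y$. By (1), the group in (3) is torsion. Its $\p^j$-torsion is the space of singular vectors of weight $z\cdot\lambda$ in $M_R(y)/\p^j$. For $j=1$ this space has dimension one in the stated case, and is zero otherwise. A singular vector modulo $\p^2$ of this weight reduces to an element of $M^2=0$. So the group is killed by $\p$.
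\end{proof}

Choose a total order on $I$. Let $\mathbb T$ be the quantum torus on invertible generators $X_i$ of weight $-\alpha_i$, with $X_iX_j=q^{(\alpha_i,\alpha_j)}X_jX_i$ for $i<j$. The $X_i$ satisfy the quantum Serre relations. These present $U^-$ over $\mathbb Q(v)$ \cite[\S33.1]{Lu}, so specialization gives Feigin's homomorphism
\[\psi:U^-\to\mathbb T,\qquad F_i\mapsto X_i.\]

\begin{lem}\label{sing}
Let $F$ be $k$ or the residue field of some $A_{\p_\beta}$. If $uv_y\in M_F(y)$ is a nonzero singular weight vector, then $\psi(u)\ne0$.
\end{lem}

\begin{proof}
First let $F=k$. Left multiplication by $F_i$ on $U^-$ is injective. Indeed, there is a locally nilpotent skew derivation $\partial$ with $\partial F_i=q_i^2F_i\partial+1$, and $q$ has infinite order. The same holds for right multiplication. By the Serre relations and the commutation relations, the powers of $F_i$ form an Ore set, so we may invert $F_i$.

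We claim that every nonzero singular weight vector $w\in M(\lambda)$ is a scalar times a monomial in the $F_j$ applied to $v_\lambda$. By Lemma \ref{verma}(2), $w$ has weight $z\cdot\lambda$ for some $z$. We argue by induction on the length of $z$.

For $z\ne1$, choose $i$ with $s_iz<z$, and write $\langle z\cdot\lambda,\alpha_i^\vee\rangle=-n-1$ with $n\ge1$. For a vector $w_0$ killed by $E_i$, of $i$-th weight $h$, we have
\[E_iF_i^mw_0=[m]_i\,[h-m+1]_i\,F_i^{m-1}w_0\qquad(m\in\Z),\]
where $[m]_i$ is the quantum integer at $q_i$. Thus $w'=F_i^{-n}w$ is singular in the localized module.

Write $w'=u'F_i^{-l}v_\lambda$, with $u'\in U^-$ and $l\ge0$ minimal. If $l>0$, then
\[0=E_iw'\equiv-[l]_i\,[\langle\lambda,\alpha_i^\vee\rangle+l+1]_i\;u'F_i^{-l-1}v_\lambda\pmod{U^-F_i^{-l}v_\lambda}.\]
The scalar is nonzero because $\lambda$ is dominant. So $u'\in U^-F_i$, contradicting minimality. Hence $w'\in M(\lambda)$. It has weight $s_iz\cdot\lambda$, and the claim follows.

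A reduced word for $y$ gives, in the usual way, a monomial $m$ such that $mv_\lambda$ is singular of weight $y\cdot\lambda$. Then $umv_\lambda$ is nonzero and singular. By the claim $\psi(u)\psi(m)\ne0$, so $\psi(u)\ne0$. This argument applies equally over any extension of $k$.

Finally, let $F$ be the fraction field of $A/\p_\beta$. Choose a valuation ring of $F$ dominating $A/\p_\beta$. Rescale $u$ so that it is integral with nonzero reduction. This reduction gives a singular vector over an extension of $k$, so its image under $\psi$ is nonzero.
\end{proof}

\section{Proofs of the theorems}

\noindent\textbf{Proof of Theorem \ref{A}.}
Keep the notation of \ref{def}. For $\mu\le\lambda$, the functor $M\mapsto M_\mu$ on $\mathcal O_A$ is represented by a module with a finite Verma flag. This follows from the triangular decomposition. As $A$ is complete, a summand $\tilde P(\mu)$ of this module is a projective cover of $L(\mu)$, and it also has a Verma flag.

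The module $\Hom(\tilde P(\mu),M_A(\nu))$ is a summand of $M_A(\nu)_\mu$. It is therefore free and compatible with base change. Computing its rank over $K$ and over $k$ gives
\begin{equation}\label{bgg}
(\tilde P(\mu):M_A(\nu))=[M(\nu):L(\mu)].
\end{equation}
Distinct Verma modules over $A$ have no nonzero morphisms between them. So $\Ext^1(M_A(\mu),M_A(\nu))\ne0$ implies that $\mu\ne\nu$ and that $L(\mu)$ occurs in $M(\nu)$. For $\nu=y\cdot\lambda$, Lemma \ref{verma}(2) then forces $\mu=z\cdot\lambda$ with $z>y$.

We can consequently reorder the flag of $\tilde P(x\cdot\lambda)$ to obtain an exact sequence
\[0\to P'\to\tilde P(x\cdot\lambda)\to P\to0.\]
Here the flag of $P'$ has no weight in $W\cdot\lambda$. The module $P$ is filtered by the $M_A(y)$, with the $\preceq$-smallest at the bottom. It is indecomposable, being a nonzero quotient of a projective cover of a simple module. For $R=A$ or $A_\p$ we have $\Hom(P'_R,M_R(y))=0$. Hence
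\begin{equation}\label{proj}
\begin{gathered}
\Hom(P,M_A(y))=\Hom(\tilde P(x\cdot\lambda),M_A(y)),\\
\Ext^1(P_\p,M_{A_\p}(y))=0.
\end{gathered}
\end{equation}

Define $\mathbb VM=(\mathbb T\otimes_{U^-}M)_\lambda$. This is a quantum version of Backelin's Whittaker functor \cite{Ba}. It commutes with base change, is exact on modules with Verma flags, and sends a Verma module to a free module of rank one. By Lemma \ref{verma}(1), the isotypic decomposition of $P_K$ makes $\mathbb VP$ a lattice. We show that it is perfect and indecomposable.

Condition (a) follows from the flag of $P$.

For (b), choose a basis $f_1,\dots,f_r$ of $\Hom(P,M_A(y))$. The image of
\[(\mathbb Vf_1,\dots,\mathbb Vf_r):\mathbb VP\to A^r\]
is isomorphic to the stalk at $y$. By \eqref{proj}, every nontrivial $k$-linear combination of the $f_j$ reduces to a nonzero map $P\to M_k(y)$. Its image contains a nonzero singular vector, so $\mathbb V$ does not kill it, by Lemma \ref{sing}. The displayed map is therefore surjective modulo $\m$. By Nakayama's lemma the stalk is $A^r$.

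For (c), put $R=A_\p$. If $\p$ is not of the form $\p_\beta$, then $P_\p$ is a sum of Verma modules by Lemma \ref{verma}(3). Suppose that $\p=\p_\beta=(b)$. The same lemma splits $P_\p$ according to the pairs $y<z=s_\beta y$. Each part is an extension of copies of $M_R(z)$ by copies of $M_R(y)$, classified by a matrix over $R/bR$. Diagonalizing this matrix writes it as a sum of modules $M_R(y)$, $M_R(z)$, and nonsplit extensions $\mathcal D$ of $M_R(z)$ by $M_R(y)$. By \eqref{proj}, $M_R(z)$ is not a summand.

Let $uv_y$ lift a nonzero singular vector of weight $z\cdot\lambda$ modulo $b$. Then
\[\mathcal D\simeq M_R(y)+(R\otimes U^-)\,b^{-1}(uv_y,v_z)\subset M_K(y)\oplus M_K(z).\]
So $\mathbb V\mathcal D$ is spanned by $(1,0)$ and $b^{-1}(c,1)$, where $c$ is the coefficient of the single monomial in $\psi(u)$. By Lemma \ref{sing}, $c$ is a unit. Thus $\mathbb V\mathcal D\simeq D(y)$, which proves (c).

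Over $K$, a morphism between these summands is given by scalars $c_y,c_z$. The conditions for it to be defined over $R$ are
\[\begin{array}{ll}
c_y\in R&\text{for }M_R(y)\to M_R(y)\text{ and }M_R(y)\to\mathcal D,\\
c_y\in bR&\text{for }\mathcal D\to M_R(y),\\
c_y,c_z\in R,\ \ c_y-c_z\in bR&\text{for }\mathcal D\to\mathcal D.
\end{array}\]
The conditions are the same after applying $\mathbb V$. Intersecting over all $\p$ gives $\End(P)=\End(\mathbb VP)$, so $\mathbb VP$ is indecomposable.

The largest element of its support is $x$. By Proposition \ref{class}, $\mathbb VP\simeq B(x)$. Equation \eqref{bgg} and Proposition \ref{change} now give the theorem. \hfill$\Box$

\bigskip
\noindent\textbf{Proof of Theorem \ref{B}.}
We map $k[[Q]]$ and $S(Q)$ to a common $W$-ring. For the second map we use the standard substitute for the logarithm given by a trace form; compare \cite{AR}.

Normalize the form on $\bar Q$ so that the shortest roots have square length $2$. Choose a finite $W$-stable set $\Omega$ of weights of $\bar\Phi$ as in the table. For $\alpha\in\bar\Phi$ put $d_\alpha=(\alpha,\alpha)/2$ and
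\[n_\alpha=\sum_{\omega\in\Omega,\ \langle\omega,\alpha^\vee\rangle>0}\langle\omega,\alpha^\vee\rangle^2.\]
\[\begin{array}{c|l|l}
\bar\Phi&\Omega&n_\alpha\\\hline
A&\text{weights of the standard representation}&1\\
B,C,D,BC&\text{the vectors }\pm\varepsilon_i&1,\ 2\text{ or }4\\
G_2&\text{short roots}&2\text{ or }6\\
F_4&\text{short roots}&6\text{ or }12\\
E_6,\ E_7&\text{a minuscule orbit}&6,\ 12\\
E_8&\text{roots}&60
\end{array}\]
As $p$ is good, it divides no $d_\alpha n_\alpha$.

Let $\Gamma$ be the lattice generated by $\bar Q$ and $\Omega$. Then $A'=k[[\Gamma]]$ is a $W$-ring, with $a_s'=t^{\bar\alpha_s}-1$. The projection $Q\to\bar Q$ induces a homomorphism $k[[Q]]\to A'$ to which Proposition \ref{change} applies.

Next define
\[\varphi(\gamma)=\sum_{\omega\in\Omega}(\omega,\bar\gamma)\,t^\omega\in A'\qquad(\gamma\in Q).\]
The coefficients are integers, and $\varphi$ is additive and $W$-equivariant. Put $\alpha=\bar\alpha_s$. Grouping $\omega$ with $s\omega$ gives
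\[\varphi(\alpha_s)=d_\alpha\sum_{m=\langle\omega,\alpha^\vee\rangle>0}m\,t^\omega(1-t^{-m\alpha}).\]
This is $1-t^{-\alpha}$ times an element with constant term $d_\alpha n_\alpha\ne0$. So $\varphi$ extends to an equivariant local homomorphism $S(Q)\to A'$ sending $\alpha_s$ to a unit times $a_s'$.

Applying Proposition \ref{change} twice, we get
\[m_y^{k[[Q]]}(\uw)=m_y^{A'}(\uw)=m_y^{S(Q)}(\uw).\]
By \eqref{rec} and Remark \ref{abe}, $\kappa^p_{y,x}={}^pP_{y,x}(1)$. Theorem \ref{A} concludes the proof. \hfill$\Box$

\bigskip
\noindent\textbf{Proof of Theorem \ref{C}.}
Let $W_J\simeq\mathfrak S_{p+1}$ be generated by $s_1,\dots,s_p$. Let $y$ be its longest element and $\uu$ a reduced word for $y$. Put $\uw=(\uu,s_0,\uu)$, and choose $\preceq$ so that $W_J$ is an initial segment. By Theorem \ref{A} and \eqref{rec}, it suffices to prove that
\[m_y^{S(X)}(\uw)=0\qquad\text{and}\qquad m_y^{k[[X]]}(\uw)>0.\]

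Over any $W$-ring, put $N=N(\uw)$ and $L=N(\uu,\uu)$. A subexpression of $\uw$ has its product in $W_J$ exactly when it omits $s_0$. So \eqref{basis} gives $N^y=L^y$. Write the subexpressions of $(\uu,\uu)$ as pairs $(e,e')$, and put
\[g(e,e')=\pi(e)(a_{s_0}).\]
We have $(\theta_{s_0}N(\uu))_{W_J}=N(\uu)\cdot a_{s_0}$. Taking the part supported on $W_J$ commutes with $\theta_s$ for $s\in W_J$. Hence $N_{W_J}=gL$, and
\begin{equation}\label{form}
N_{[y]}=gL^y\subset L^y=N^y.
\end{equation}

For $S(X)$, Proposition \ref{change} allows us to reduce modulo $p$. Then $W_J$ fixes $\alpha_0$, since $s_1(\alpha_0)=\alpha_0+p\alpha_1$. So $g$ is a constant in $\m$, and $m_y^{S(X)}(\uw)=0$.

Now let $A=k[[X]]$. Put $\varepsilon_1=\varpi_1$ and $\varepsilon_{i+1}=\varepsilon_i-\alpha_i$ for $1\le i\le p$. The group $W_J$ permutes the $\varepsilon_i$. They are completed to a basis of $X$ by the $W_J$-invariant elements
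\[\varpi_0,\qquad\gamma=\alpha_0+p\varepsilon_1,\qquad\varpi_i-(\varepsilon_1+\dots+\varepsilon_i)\quad(2\le i\le p).\]
Put $z_i=t^{\varepsilon_i}-1$. For $1\le i\le p$, the element $a_{s_i}$ is a unit times $z_i-z_{i+1}$. So $N(\uu)$ is the equivariant cohomology of the Bott--Samelson variety of $\uu$ for $GL_{p+1}$, with scalars extended from $k[z_1,\dots,z_{p+1}]$ to $A$.

In the same way, the equivariant cohomology of the flag variety gives the ring $Z$ spanned over $A$ by the functions $v\mapsto v(f)$ on $W_J$, for $f\in A$. The quotient $Z/\m Z$ is the coinvariant algebra of $\mathfrak S_{p+1}$, with generators $Z_i:v\mapsto v(z_i)$.

The Bott--Samelson map is proper and birational. By localization to the fixed points, its push-forward $\pi_*:N(\uu)\to Z$ has the form
\[(\pi_*f)(v)=\sum_{\pi(e)=v}c_ef(e),\qquad c_e\in K,\qquad\sum_{\pi(e)=v}c_e=1.\]
For $h\in L^y$, define a function on $W_J$ by
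\[(\tau h)(v)=\sum_{\pi(e)=v,\ \pi(e')=v^{-1}y}c_e\,v(c_{e'})\,h(e,e').\]
By \eqref{basis}, $L$ is spanned by functions $f(e)\,\pi(e)(f'(e'))$ with $f,f'\in N(\uu)$. The map $\tau$ sends such a function to
\[v\longmapsto(\pi_*f)(v)\cdot v\bigl((\pi_*f')(v^{-1}y)\bigr).\]
Write $\pi_*f'$ as a sum of functions $v\mapsto f_1\,v(f_2)$. The second factor is then a sum of functions $v\mapsto v(f_1)\,y(f_2)$, so it lies in $Z$. Thus $\tau$ is an $A$-linear map $L^y\to Z$.

Finally, $\tau(g)$ is the function $v\mapsto v(a_{s_0})$, which is $t^\gamma(1+Z_1)^{-p}-1$. In characteristic $p$ this gives
\[\tau(g)\equiv-\frac{Z_1^p}{1+Z_1^p}\pmod{\m Z}.\]
The monomial $Z_1^p$ belongs to the standard monomial basis of the coinvariant algebra of $\mathfrak S_{p+1}$, so it is nonzero. Hence $g\notin\m L^y$. Since $1\in L^y$, equation \eqref{form} gives $m_y^{k[[X]]}(\uw)>0$. \hfill$\Box$

\end{document}
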